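\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\sub}[1]{\par\smallskip\noindent\textit{#1}}

\title{Collapse of Self-Attracting Walks and Polygons\\ in the Cubic Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A \textit{contact} of a self-avoiding walk in $\Z^3$ is a pair of adjacent vertices that the walk visits at non-consecutive times. The \textit{interacting self-avoiding walk} weights each walk on $n$ vertices by a factor $e^\beta$ per contact.

We prove that this walk is collapsed when $\beta$ is large. Its partition function is $\exp(\kappa n-\Theta(n^{2/3}))$, and its diameter is $n^{1/3+o(1)}$ with high probability. The same holds for polygons. The proof joins two dense configurations through a thin layer and removes the resulting cycles with switch moves.
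\end{abstract}

\section*{Introduction}

A lattice polymer model puts a weight on the paths of a given length and asks for the shape of a typical path. Uniform self-avoiding walks describe a swollen chain in a good solvent. Hamiltonian paths of a box describe a compact chain, but the box is imposed by hand. A chain in a poor solvent should become compact by itself, because its monomers attract one another. This is called \textit{collapse}.

\head{Collapse: history and difficulty.} The standard model goes back to Orr \cite{Orr}. At low temperature its size in dimension $d$ is expected to be $n^{1/d}$, and Owczarek, Prellberg and Brak \cite{OPB} predicted a surface factor $\exp(-cn^{(d-1)/d})$ in the partition function. P\'etr\'elis and Torri \cite{PT} list the existence of the transition as an open problem. They point out that the free energy never becomes linear in $\beta$. The compact phase keeps the entropy of Hamiltonian paths, so there is no finite list of ground states to expand around.

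\head{Collapse in the cubic lattice.} Let $Z_n$ be the sum of $e^{\beta\cdot\#\text{contacts}}$ over the nearest-neighbour self-avoiding walks in $\Z^3$ that start at the origin and have $n$ vertices. Dividing by $Z_n$ turns these weights into a probability measure. A \textit{polygon} is a cycle in $\Z^3$. Polygons are weighted in the same way and counted up to translation.

\head{Theorem I.1.} There is $\beta_0$ such that for every $\beta\ge\beta_0$ there are $\kappa,c,C>0$ with
\[
\exp(\kappa n-Cn^{2/3})\le Z_n\le\exp(\kappa n-cn^{2/3})
\]
for all large $n$. For even $n$ the same bounds hold for polygons, with the same $\kappa$.

\head{Theorem I.2.} Let $\beta\ge\beta_0$ and let $n$ be large. With probability at least $1-e^{-n^{1/3}}$, the walk has diameter at most $n^{1/3}(\log n)^{11}$, and its projection on each coordinate plane has at most $Cn^{2/3}$ points. For even $n$ the same holds for polygons.

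\medskip
Any $n$ vertices have diameter at least $n^{1/3}-1$, so the size exponent is $1/3$. For $\beta\le0$, submultiplicativity gives $Z_n\ge ce^{\kappa n}$, where $\kappa$ is the free energy. Thus Theorem I.1 exhibits a phase transition in the surface term. We do not obtain a numerical value of $\beta_0$, and we do not show that $\kappa$ has a singularity.

\head{Method.} We use the main idea of Kazazi's work on Hamiltonian cycles in grids \cite{Kaz}: a space-filling curve may be allowed to break into cycles, provided that \textit{ports} remain at which a switch move rejoins them. With it we implant the dense part of a walk in an equilibrium state and recover some of its surface energy.

The obstacle is that $\Z^3$ is bipartite. A dense configuration carries a conserved flux, and a mismatch of flux can only be absorbed by vacancies. In the worst case these cost as much as the surface that was removed. We absorb flux at the optimal rate, and show that the worst case requires regions of low entropy.

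\head{Related work.} Tesi, Janse van Rensburg, Orlandini and Whittington \cite{TJOW} proved that the free energy exists for polygons at every $\beta$, and agrees with that of walks when $\beta\le0$. Weak attraction is treated, for related models, in \cite{Uel,HH,BSW}. Collapse has been proved for partially directed walks \cite{BGW,CNP,LP} and prudent walks \cite{PT} in the plane. Random walks without self-avoidance, penalized by the boundary of their range, are studied in \cite{BY,BP}. We know of no published proof of collapse for the model above.

Several of our tools are borrowed. Merging cycles at unit squares was used by Umans and Lenhart \cite{UL}. Currents and brickwork patterns come from the dimer model, as in Chandgotia, Sheffield and Wolfram \cite{CSW}. Our contours follow the outline of Pirogov--Sinai theory \cite{Zah}.

\medskip
Chapter 1 sets up the moves and the equilibrium state. Chapter 2 deduces Theorem I.1 from a surface estimate, Proposition 2.2. Chapter 3 proves that estimate using Lemma 3.3, whose proof occupies Chapter 4. Chapter 5 proves Theorem I.2.

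\section{Structural properties of configurations in the cubic lattice}

\head{Notation.} A vertex is \textit{black} if its coordinate sum is even, and \textit{white} otherwise. We direct every edge $e$ from black to white and write $\vec e$ for its unit vector. The \textit{flux} of a set of edges through a surface is the signed number that cross it. Distances are in the sup norm, except in Section 1.2. In integrals, a vertex stands for the unit cube centred at it.

A \textit{configuration} is a set of edges with maximum degree at most two. It is a \textit{forest} if it has no cycle. A vertex is \textit{vacant} if its degree is zero, \textit{occupied} otherwise, and an \textit{end} if its degree is one. A \textit{boundary edge} is a lattice edge with exactly one occupied endpoint. If $F$ has $N(F)$ occupied vertices and $b(F)$ boundary edges, its \textit{weight} is
\[
w(F)=e^{\lambda N(F)-Jb(F)},\qquad J=\beta/2 .
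\]
We choose $\lambda$ in Section 1.3. A walk on $n$ vertices has $2n+1-b/2$ contacts, and a polygon has $2n-b/2$. So $w$ defines the measures of the Introduction.

We use the following standard facts.
\begin{enumerate}
\item[(F1)] Any $j\ge1$ points in a cube of side $L$ lie in a connected subset of size at most $CLj^{2/3}$. (Join them to a grid of lines with spacing $Lj^{-1/3}$.)
\item[(F2)] A set $V$ filling at most half of a cube has at least $c|V|^{2/3}$ boundary edges inside the cube.
\item[(F3)] If each coordinate-plane projection of $V$ has at most $j$ points, then $|V|\le j^{3/2}$ (Loomis--Whitney).
\item[(F4)] Given $X$, at most $C^j$ sets of size $j$ contain $X$ and have a point of $X$ in every component.
\item[(F5)] For a random element $\xi$ and positive weights $w$, we have $\Ent(\xi)+\E\log w(\xi)\le\log\sum w$, where $\Ent$ is Shannon entropy.
\end{enumerate}

\subsection{Ports and switch moves}

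\head{Definitions.} A \textit{port} of $F$ is a pair of edges of $F$ that are opposite sides of a unit square. If they lie in different components, we may \textit{switch} the port by replacing them with the other two sides. Degrees do not change. If one of the two components is a cycle, they merge; compare \cite[Lemma 1.4.1]{Kaz}.

A family of ports is \textit{disjoint} if no edge belongs to two of them. Two vertices are \textit{linked} if they are joined by a chain of edges of $F$ and squares of the family.

\head{Lemma 1.1.} Given a finite configuration and a disjoint family of ports, we can switch some of the ports so that every remaining cycle covers a whole class of linked vertices.

\sub{Proof.} Switch unused ports for as long as one of them joins a cycle to another component. Unused ports keep their edges, and components only merge. When we stop, no port leaves a cycle. $\square$

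\subsection{Repairing a configuration}

In this section distances are in the $\ell^1$ norm, and $S_t=\{v:|v|_1=t\}$. We use Haxell's theorem \cite{Hax}: if the vertices of a graph of maximum degree $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.

\head{Lemma 1.2.} For large $t$ there is $B\subset S_t$ such that $S_t\setminus B$ can be matched into $S_{t-1}$, the points of $B$ are at mutual distance greater than two, and each has at least two neighbours in $S_{t-1}$.

\sub{Proof.} We use six phases, one for each coordinate unit vector $e$. A phase treats the vertices $v$ with $v\cdot e\ge t/3$ that are neither matched nor in $B$. Put $v^0=v$, and let $v^{j+1}$ be the partner of $v^j-e$ if it has one. Each step lowers $v^j\cdot e$ by one. Sequences with different starting points are disjoint.

Let $\Delta$ be the size of a ball of radius $400$. If a sequence stops within $100\Delta$ terms, we augment the matching along it. In the other sequences, call one of the first $100\Delta$ terms \textit{allowed} if it has two neighbours in $S_{t-1}$ and is at distance greater than two from the present $B$.

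The points added in any one phase will be more than $400$ apart. So among $100$ consecutive terms, each earlier phase excludes at most five, and at least $74$ are allowed. Haxell's theorem gives one allowed term from each sequence, at mutual distance greater than $400$. Shift the matching along the sequence up to that term, and put the term in $B$. After six phases every vertex is matched or in $B$. $\square$

\head{Lemma 1.3.} There is $t_0$ with the following property. Any finite forest can be changed inside the ball $|v|_1\le t_0$ to a forest with at most two ends in this ball. These ends lie on some $S_t$ with $2\le t<t_0$, and all vertices inside $S_t$ are vacant.

\sub{Proof.} Delete the edges that have an endpoint with $|v|_1<t_0$. The ends in the ball now lie on $S_{t_0}$.

Suppose that they lie on $S_t$ and that the inside is vacant. We perform a \textit{step} as follows. First extend each end outside $B$ along the matching of Lemma 1.2. Then treat the ends in $B$ one at a time. Each has two inner neighbours, both of degree at most one. At most one of these is the other end of its own path, and we attach it to another one. No cycle forms. Each end has either moved to $S_{t-1}$ or been joined to another end.

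Start with $m\ge3$ ends and perform two steps, in which $j$ joins occur. Consider the connected graph on $S_{t-1}\cup S_{t-2}$. Delete the at most $3j$ vertices used by the joined ends. Each surviving end has used two adjacent vertices, which we contract to a marked vertex. The resulting graph has at most $1+15j$ components, maximum degree at most $10$, and $m-2j$ marks.

In a rooted spanning tree of each component, repeatedly cut off a lowest subtree with at least three marks. It has at most $21$ marks, and at most two marks per component are left over. In each subtree some mark is connected to two others by paths with unmarked interior. At least one of those two belongs to a different path of the forest. Join the two ends along the connecting path, retracting either by one edge if necessary.

In all we have made at least $\max(j,(m-2-32j)/21)\ge(m-2)/53$ joins, and the remaining ends lie on $S_{t-2}$. After $O(\log t_0)$ such rounds at most two ends remain. $\square$

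\head{Proposition 1.4.} Let $F$ be a finite configuration. Let $T$ be a finite connected vertex set that contains every end and meets every cycle of $F$. Then some polygon agrees with $F$ at distance greater than $C$ from $T$. It may be required to pass within distance $C$ of a given vertex of $T$.

\sub{Proof.} Delete from every cycle an edge with an endpoint in $T$. Walk through $T$, finishing at the given vertex, and apply Lemma 1.3 centred at each vertex in turn. The ends left by one application lie in the next ball. We finish with a forest that has at most two ends. If it is a path, close it through the vacant inside of the last sphere. If it is empty, take a unit square there. $\square$

\medskip
We call this \textit{repairing $F$ along $T$}. It changes $N$ and $b$ by at most $C|T|$. Given $T$ and the result, there are at most $e^{C|T|}$ possibilities for $F$.

\subsection{The reference state}

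\head{Definitions.} A \textit{trace} on a vertex set $\Lambda$ is a set of edges, each with an endpoint in $\Lambda$, such that every vertex of $\Lambda$ has degree zero or two and no cycle lies in $\Lambda$. Its weight counts only the vertices and boundary edges contained in $\Lambda$.

Let $\Xi_L$ be the total weight of the traces on a cube of side $L$, and let $H_L$ count those with no vacant vertex. Restriction to subcubes shows that
\[
p(\lambda,J)=\lim L^{-3}\log\Xi_L\ge0,\qquad h=\lim L^{-3}\log H_L
\]
exist and equal the corresponding infima.

The \textit{current} of a cube is the sum of $\frac12\vec e$ over all pairs formed by a vertex of the cube and an edge $e$ of the configuration at that vertex. A cube of side $k$ is \textit{frozen} if its current has $\ell^1$ norm greater than $\gamma k^3$, where $\gamma$ is given by the next lemma.

\head{Lemma 1.5.} We have $h>0$. There is $\gamma<1$ such that, for large $k$ and for $\lambda$ close to $-h$, the sum of $e^{\lambda N}$ over the frozen traces on a cube of side $k$ is at most $e^{-hk^3/4}$.

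\sub{Proof.} Let $a\in\{\pm1\}^3$ and let $L$ be odd. Call an edge pattern on a cube of side $L$ \textit{$a$-perfect} if every vertex has degree two and every edge satisfies $\vec e\cdot a=1$. Cycles are permitted. By symmetry, the number of such patterns does not depend on $a$.

The edges with $\vec e\cdot a=1$ form disjoint honeycomb lattices. An $a$-perfect pattern is the complement of a perfect matching of these lattices. Take one such matching for $a$ and one for $-a$. In their union, the function $v\mapsto v\cdot a$ is monotone along every path, so there is no cycle. Hence there are at most $\sqrt{H_L}$ patterns that are $a$-perfect. There are at least $2^{cL^3}$, since a honeycomb lattice is covered by disjoint hexagons. Thus $h>0$.

In a frozen trace there is an $a$ for which more than $\gamma k^3$ vertices have two edges with $\vec e\cdot a=1$. Cutting the cube into cubes of side $L$ bounds the number of frozen traces by
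\[
8\,(2\sqrt{H_L})^{k^3/L^3}\,16^{(1-\gamma)L^3k^3+3Lk^2}.
\]
Take $L$ large and then $\gamma$ close to $1$. The bound is then at most $e^{2hk^3/3}$, while $N>\gamma k^3$. $\square$

\head{Lemma 1.6.} Fix $\eta\in(0,\frac12)$. For each $J$ there are $\lambda$ and a random configuration $\pi$, with no ends or cycles and with law invariant under all lattice symmetries, such that the following hold with $p=p(\lambda,J)$.
\begin{enumerate}
\item[(a)] Each vertex is vacant with probability $\eta$.
\item[(b)] The trace $\pi_\Lambda$ on any finite $\Lambda$ satisfies $\Ent(\pi_\Lambda)+\E\log w(\pi_\Lambda)\ge p|\Lambda|$.
\item[(c)] As $J\to\infty$, we have $\lambda\to-h$ and $p\to0$, and a given edge is a boundary edge with probability $o(1/J)$. If also $k\to\infty$, a given cube of side $k$ is frozen with probability $o(1)$.
\end{enumerate}

\sub{Proof.} The function $p(\cdot,J)$ is convex with limiting slopes $0$ and $1$. Choose $\lambda$ at which $1-\eta$ is a subgradient.

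By the variational principle \cite{Kel}, $p$ is the maximum of entropy plus $\lambda N-Jb$, per vertex, over translation-invariant laws on configurations with no ends or cycles. A maximizer is obtained as a limit of translation averages of $w$-distributed traces on large cubes. Limits of maximizers at $\lambda'\downarrow\lambda$ and $\lambda'\uparrow\lambda$ are maximizers whose densities are the two one-sided derivatives. Mix them to get density $1-\eta$, and average over the symmetries. This gives (a). It also gives (b), since $\Ent(\pi_\Lambda)$ is at least $|\Lambda|$ times the entropy per vertex.

As $J\to\infty$, $\Xi_L$ decreases to $1+e^{\lambda L^3}H_L$. Taking infima, $p(\cdot,J)$ decreases to $\max(0,\lambda+h)$. Convexity gives $\lambda\to-h$ and $p\to0$. The variational principle at $J/2$ bounds $J/2$ times the density of boundary edges by $p(\lambda,J/2)-p=o(1)$.

Finally, restriction to cubes of a large fixed side gives $\Xi_k=e^{o(k^3)}$. By Lemma 1.5 this remains true if the weights of frozen traces are multiplied by $e^{hk^3/4}$. The last claim follows from (b) and (F5). $\square$

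\subsection{Summary}

Cycles that are linked by ports can be merged without changing the weight. Other defects can be removed at a cost proportional to the size of a set that connects them. The state $\pi$ is the dense medium in which we will implant pieces of a walk.

\section{The partition function}

\head{Scales.} In Chapter 3 we choose a small $\delta$, then a smaller $\eta$, and then a large $K$. Afterwards $J$ is taken large. Until Section 2.3, constants do not depend on $J$, and $o(1)$ refers to $J\to\infty$. Let $k$ and $\ell$ be powers of two with $J^{1/50}\le k<2J^{1/50}$ and $KJ\le\ell<2KJ$. Put
\[
r=k^{36},\qquad M=k^{40}.
\]
Then $Mk=o(J)$ and $\ell=o(M^2/k)$. We fix nested grids of \textit{cells} of side $k$, cubes of side $M$, and \textit{blocks} of side $\ell$. Two blocks are \textit{neighbours} if they touch, and connectivity of blocks refers to this relation.

\subsection{The surface of a forest}

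\head{Definitions.} Let $F$ be a finite forest, and let $X$ be a finite set of \textit{marked} blocks that contains its ends. A block is \textit{defective} if it is marked or if at least a fraction $\eta$ of its cells are frozen. It is \textit{full} if at most a fraction $\delta$ of its vertices are vacant, and \textit{thin} if at most a fraction $\delta$ are occupied.

A block is \textit{dense} if it and its neighbours are full and not defective. It is \textit{dilute} if they are thin and not defective. All other blocks are \textit{mixed}. A dense block is never a neighbour of a dilute one.

Let $D$ be the infinite component of the blocks that are not dense. Split it into the empty dilute blocks $D_0$, the other dilute blocks $D_1$, and the mixed blocks $D_2$. The \textit{surface} is $\Sigma=D_1\cup D_2$, and the \textit{solid} $S$ is the complement of $D_0$. An \textit{island} is a component of the complement of $D_0\cup D_1$. We call $X$ \textit{admissible} for $F$ if it contains the ends and $X\subset D$.

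A block of $S$ with a neighbour outside $S$ lies in $\Sigma$. So (F3) gives $|S|\le|\Sigma|^{3/2}$.

\head{Lemma 2.1.} If $I$ is an island or a component of $S$, then $I\cap D$ is connected.

\sub{Proof.} We use Tim\'ar's parity argument \cite{Tim}. Both $I$ and $D\cup I^c$ are connected, and no block of $I\setminus D$ has a neighbour in $I^c$. Suppose that $I\cap D$ has distinct components $U$ and $U'$, and colour the edges from $U$ to $I^c$ in the graph of blocks. Every triangle has an even number of coloured edges. Triangles generate the cycle space, so the same holds for every closed walk. But a walk from $U$ to $U'$ in $D\cup I^c$ has an odd number, and a walk back in $I$ has none. $\square$

\medskip
The following estimate is proved in Chapter 3.

\head{Proposition 2.2.} Fix $X,D,D_1,D_2$. The finite forests for which $X$ is admissible and which give rise to these sets have total weight at most
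\[
\exp\big(p\ell^3|D^c|+CJ\ell^2|X|-cJ(\ell^2|D_2|+|D_1|)\big).
\]

\head{Corollary 2.3.} Fix $X$. Summing over the finite forests for which $X$ is admissible,
\[
\sum_F w(F)\exp\big(-p\ell^3|D^c|+cJ\ell^2|D_2|+2|\Sigma|\big)\le\exp(CJ\ell^2|X|).
\]

\sub{Proof.} Each component of $S$ contains a marked or nonempty block. If it meets a path of $F$, it contains the ends of that path. So it always contains a marked block. By Lemma 2.1, so does every component of $\Sigma$. Each component of $\Sigma^c$ lies in $D_0$ or in $D^c$. Hence (F4) bounds the number of triples $(D,D_1,D_2)$ with $|\Sigma|=j$ by $C^j$. Now sum Proposition 2.2, decreasing $c$. $\square$

\subsection{The pressure vanishes}

\head{Proposition 2.4.} For large $J$ we have $p=0$.

\sub{Proof.} Let $\Lambda$ be a cube of $n^3$ blocks. Regard $\pi_\Lambda$ as a finite forest, and mark the blocks that touch $\Lambda$ from outside. Among the components of non-dense blocks, select the infinite one and those with at least $j$ mixed blocks. Let them contain $m_j$ mixed blocks, and $V_j$ blocks of $\Lambda$.

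By (F1) we can extend the marks to a connected set $X$ that meets all selected components, with $|X|\le Cn^2+Cn(m_j/j)^{2/3}$. This $X$ is admissible, $|D_2|\ge m_j$, and $|D^c|\le n^3-V_j$. Sum Corollary 2.3 over $X$ using (F4), and apply (F5) and Lemma 1.6(b). We get
\[
\E\big[p\ell^3V_j+cJ\ell^2m_j\big]\le CJ\ell^2\,\E\big[n(m_j/j)^{2/3}\big]+O_J(n^2).
\]
Write $\bar m_j=\limsup n^{-3}\E m_j$, and define $\bar V_j$ in the same way. Young's inequality gives $\bar m_j\le Cj^{-2}$ and $p\bar V_j\le Cj^{-2}$.

Suppose that $p>0$. Then $\bar V_j\to0$ as $j\to\infty$. By (F3), a finite component with $i$ mixed blocks has at most $i^{3/2}$ blocks. So $V_j-V_{2j}\le\sqrt{2j}\,m_j$. Summing over $j,2j,4j,\dots$ gives $\bar V_j\le Cj^{-3/2}$, with $C$ independent of $J$.

Away from the marks, a mixed block and its neighbours contain either a fraction $c\eta$ of frozen cells or $c\delta\ell^2$ boundary edges. By Lemma 1.6(c), mixed blocks have density $o(1)$. So the unselected components have density at most $\sqrt j\,o(1)$. By (F2), the number of vacancies in a full block is at most $C\ell$ times its number of boundary edges, so these vacancies also have density $o(1)$. Altogether
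\[
\eta\le Cj^{-3/2}+\sqrt j\,o(1).
\]
This is false if we take first $j$ and then $J$ large. $\square$

\subsection{Proof of Theorem I.1}

In this section $J$ is fixed and constants may depend on it. Let $W_n$ and $P_n$ be the total weights of the walks and of the polygons on $n$ vertices. Then $Z_n=e^{\beta+\kappa n}W_n$ with $\kappa=2\beta-\lambda$. Let $n^*$ be the even member of $\{n,n+1\}$. Deleting an edge or a vertex from a polygon gives $W_n\ge cP_{n^*}$.

\head{Lemma 2.5.} For even $m,n\ge4$ we have $P_{m+n}\ge\frac12P_mP_n$ and $P_n\ge e^{-Cn^{2/3}}$.

\sub{Proof.} The first bound is the usual concatenation \cite{MS}. A polygon has an edge in its rightmost plane and one in its leftmost plane. Exchange the other two coordinates of the second polygon if necessary. Place it to the right of the first so that these edges form a port, and switch. The total number of boundary edges does not increase.

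Let $\Lambda$ be a union of blocks forming a cube of side $L$. Marking the surrounding blocks, Corollary 2.3 gives $\Xi_L\le e^{CL^2}$. Let $\xi_j$ be the weight of the traces on $\Lambda$ with $j$ occupied vertices, and let $N=N(\pi_\Lambda)$. Lemma 1.6(b) and (F5), applied conditionally on $N$, give $\E\log\xi_N\ge-\log(L^3+1)$. Since $N\ge L^3/2$ with probability at least $1-2\eta$, some $j\ge L^3/2$ has $\xi_j\ge e^{-CL^2}$.

Repair these traces along the boundary of $\Lambda$. For large $L$ we find an even $m\in[L^3/3,2L^3]$ with $P_m\ge e^{-Cm^{2/3}}$. So for every large $n$ there is such an $m$ in $[n/24,n/2]$. Concatenation and induction on $n$ give the second bound. $\square$

\medskip
This proves the lower bounds. For the upper bounds we assign marks to each walk. There are at most $n$ dense blocks. Among $n^{2/3}$ vertical lines of blocks near an end, one contains at most $n^{1/3}$ of them. So a path of blocks leads from each end to infinity through at most $Cn^{1/3}$ dense blocks. Mark these blocks and the two that contain the ends.

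The marks are admissible, and there are at most $e^{Cn^{1/3}\log n}$ possibilities for them. Corollary 2.3 and Proposition 2.4 give
\begin{equation}\label{tail}
\sum_{\text{walks }\omega}w(\omega)\,e^{2|\Sigma|}\le e^{Cn^{1/3}\log n}.
\end{equation}
Since $|\Sigma|\ge|S|^{2/3}\ge cn^{2/3}$, we have $W_n\le e^{-cn^{2/3}}$ for large $n$. The bound for polygons follows from $W_n\ge cP_{n^*}$. $\square$

\subsection{Summary}

Theorem I.1 has been reduced to Proposition 2.2, which charges each block of the surface.

\section{Proof of the surface estimate}

We cut out each island and glue it to $\pi$. Section 3.1 bounds the weight of the island by the cost of the gluing. Sections 3.2 and 3.3 show that this cost is less than the number of boundary edges that were cut away. In these three sections $c$ and $C$ are absolute constants, and $C_\delta$ depends only on $\delta$.

\subsection{Gluings}

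\head{Definitions.} Let $A$ and $\Omega$ be disjoint vertex sets in the interior of a cube of side $\Delta$. Assume that every neighbour of $A$ lies in $A\cup\Omega$. A \textit{gluing} of a trace $\alpha$ on $A$ to $\pi$ consists of a configuration, a connected subset $T$ of the cube, and a disjoint family of ports in $\Omega$, such that:
\begin{enumerate}
\item the configuration agrees with $\alpha$ at the vertices of $A$, and with $\pi$ at the vertices outside $A\cup\Omega$;
\item $T$ contains all ends, and every occupied vertex of $\Omega$ is linked to $T$ within $\Omega$.
\end{enumerate}
The \textit{cost} of the gluing is
\[
\#\{\text{boundary edges with an endpoint in }\Omega\}+\frac{|\Omega|}{Mk}+C_0(|T|+\Delta),
\]
where $C_0$ is a large constant. Let $\cost(\alpha)$ be the expectation over $\pi$ of the least cost.

\head{Lemma 3.1.} The traces on $A$ with $\cost(\alpha)\le y$ have total weight at most $e^{p|A|+Jy}$.

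\sub{Proof.} Call this total weight $\xi$. Tile a cube $\Lambda$ by $n^3$ copies of the cube of side $\Delta$. In each copy take an independent sample from these traces, with probability proportional to weight, and glue it to $\pi$ at least cost. Keep the edges with an endpoint in $\Lambda$.

Join the sets $T$, the outer boundary of $\Lambda$, and a vertex well outside $\Lambda$ into a connected set $T^*$. This adds $C\Delta n^3+O(\Delta^2n^2)$ vertices. Every cycle meets a copy of $\Omega$, so after applying Lemma 1.1 every cycle meets $T^*$. Repair along $T^*$ so that the polygon leaves $\Lambda$. It leaves a trace on $\Lambda$.

Let $\Phi$ be the part of $\Lambda$ outside the copies of $A\cup\Omega$. The samples and $\pi_\Phi$ are determined by the new trace, by $T^*$, and by their own edges near $T^*$. By (F4), at most $C\E|T^*|$ entropy is lost. The repair changes the logarithm of the weight by at most $CJ|T^*|$. These losses and $(p+|\lambda|)|\Omega|$ per copy are covered by $J$ times the last two terms of the cost. So (F5) and Lemma 1.6(b) give
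\[
\log\Xi_{n\Delta}\ge n^3\log\xi+p(|\Lambda|-n^3|A|)-n^3Jy-O(J\Delta^2n^2).
\]
Divide by $n^3$ and let $n\to\infty$. $\square$

\subsection{Smoothed currents}

\head{Definitions.} Let $\rho$ be a smooth probability density on $[-r,r]^3$ with the symmetries of the cube. We take its derivatives of order $j$ to be $O(r^{-3-j})$, and $\sum_v\rho(x-v)=1$. For an edge $e$ put $\rho_e(x)=\int_e\rho(x-y)\,dy$. A configuration $F$ defines the functions
\[
u=\sum_{v\text{ occupied}}\rho(\cdot-v),\qquad
\sigma=\sum_{e\in F}\vec e\,\rho_e,\qquad
B=\sum_{\text{boundary edges }e}\rho_e .
\]
Put $\nu=\dv\sigma$ and $g=\sum_{i=1}^3(|\partial_iu|-|\nu|)_+$. Let $\varphi$ be the convolution of $\rho$ with the indicator of the frozen cells.

\head{Lemma 3.2.} At distance more than $2r$ from the ends of $F$:
\begin{enumerate}
\item[(a)] $|\sigma|_1\le u+O(1/r)$, \ $|\sigma|_\infty\le u/2+O(1/r)$, \ and $|\sigma|_1\le\gamma+\varphi+o(1)$.
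\item[(b)] $3|\nu|+g\le B+O(r^{-2})$, and hence $3|\nabla u|_\infty\le B+2g+O(r^{-2})$.
\item[(c)] Consider a coordinate square of even side $a\ge r$ made of faces of unit cubes. The fluxes of $\sigma$ and $F$ through it differ by at most $Cra$ plus $C$ times the number of boundary edges within distance $2r$.
\end{enumerate}

\sub{Proof.} For (a), note that degrees are at most two and that the edges with a given $\vec e$ form a matching. For the third bound, replace $\rho$ by a constant on each cell.

For (b), let $\varepsilon(v)$ be $1$ on black and $-1$ on white vertices. Then $\nu=2\sum\varepsilon(v)\rho(\cdot-v)$, summed over occupied $v$. Let $e^\pm$ be the edges from $v$ in the directions $\pm e_i$. Taylor's formula gives
\[
\sum_{v\text{ occupied}}\varepsilon(v)(\rho_{e^+}+\rho_{e^-})=\nu+O(r^{-2}),\qquad
\sum_{v\text{ occupied}}(\rho_{e^-}-\rho_{e^+})=\partial_iu+O(r^{-2}).
\]
In both sums the edges between occupied vertices cancel. So the boundary edges parallel to $e_i$ contribute at least $\max(|\nu|,|\partial_iu|)-O(r^{-2})$ to $B$. Sum over $i$, and use $|\nabla u|_\infty\le|\nu|+g$.

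For (c), the flux of $\sigma$ is an average of fluxes of $F$ through translates of the square by at most $r$. A sideways shift changes the flux by $O(ra)$. For a normal shift, split the box between the two squares into pairs of adjacent vertices. Only pairs with exactly one occupied vertex contribute to the net flux out of the box, and its sides contribute $O(ra)$. $\square$

\medskip
The next lemma is proved in Chapter 4. We divide each face of a cube of side $M$ into square \textit{tiles} of side $k^{37}$.

\head{Lemma 3.3.} Let $Q$ be a cube of side $M$. Let $f$ be a vector field on $Q$ with Lipschitz constant $O(1/r)$, with $|f|_1\le1+O(1/k)$, and with $|f|_\infty\le\frac12+O(1/k)$. Prescribe the edges that leave $Q$, at most two at each vertex. Let $\mathcal E$ be the sum, over the tiles, of the absolute difference between their flux and that of $f$.

Then these edges extend to a configuration in $Q$, with a disjoint family of ports and a connected set $T\subset Q$ of size $O(M^2/k)$, such that:
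\begin{enumerate}
\item[(a)] $T$ contains the ends in $Q$, and every occupied vertex of $Q$ is linked to $T$ within $Q$;
\item[(b)] at most $3\int_Q|\dv f|+3\mathcal E+O(M^2/k)$ lattice edges lead from a vacant vertex of $Q$ to a vertex that is occupied or outside $Q$.
\end{enumerate}

The factor $3$ in (b) matches the one in Lemma 3.2(b). To obtain a strict gain we need one more lemma. Its proof uses BV compactness, lower semicontinuity of weighted total variation, the relative isoperimetric inequality, and the Vitali--Besicovitch covering theorem. It also uses De Giorgi's theorem: at a point of its reduced boundary, a set of locally finite perimeter blows up to a half-space, and its perimeter in a ball is asymptotic to the area of the equatorial disc. All of these are in \cite{AFP}.

\head{Lemma 3.4.} Let $R=(0,2)\times(0,1)^2$. For every $\delta\in(0,1)$ there is a finite family of smooth, compactly supported functions $\chi:R\to[0,1]$ with the following property. If $v:R\to[0,1]$ is Lipschitz and $\int v$ and $\int(1-v)$ are both at least $\delta/2$, then some $\chi$ in the family satisfies
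\[
\int\chi|\nabla v|_\infty-\gamma\int v|\nabla\chi|_\infty+C_\delta\int v(1-v)\ge c\delta^{2/3}.
\]

\sub{Proof.} Take a sequence $\chi_1,\chi_2,\dots$ that is $C^1$-dense among such functions with support in any given compact subset of $R$. Suppose that $v_j$ violates the inequality for $\chi_1,\dots,\chi_j$ and $C_\delta=j$. Then $\int v_j(1-v_j)\to0$, and $(v_j)$ is locally bounded in BV. A subsequence converges in $L^1$ to the indicator of a set $E$ of locally finite perimeter. Its perimeter in $R$ is at least $c'\delta^{2/3}$. Writing $n_E$ for the outer normal, put
\[
\Gamma(\chi,E)=\int_{\partial^*E}\chi\,|n_E|_\infty-\gamma\int_E|\nabla\chi|_\infty .
\]

For the half-space $\{y\cdot n<0\}$, take $\chi(y)=a(y')\,a_1(y\cdot n/\epsilon)$. Here $y'$ is the component orthogonal to $n$, $a$ is a fixed bump, and $a_1$ is a bump that increases to $a_1(0)=1$. Then $\Gamma=(1-\gamma)|n|_\infty\int a+O(\epsilon)$. For small $\epsilon$ this exceeds a positive absolute constant.

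By De Giorgi's theorem, every small enough ball around a point of $\partial^*E$ supports a $\chi$ for which $\Gamma(\chi,E)$ is at least an absolute constant times the perimeter in that ball. Finitely many disjoint such balls carry perimeter at least $c'\delta^{2/3}/2$. Add their functions and approximate the sum by some $\chi_i$. If $c$ is small enough, then $\Gamma(\chi_i,E)>c\delta^{2/3}$. Lower semicontinuity now contradicts the choice of $v_j$. $\square$

\subsection{Cutting out an island}

Let $X$ be admissible for a finite forest $F$, and let $I$ be an island. Suppose that $I\cap D_2$ has $q$ blocks, of which $q'$ are defective. Let $Y$ be the $\ell/4$-neighbourhood of $I\cap D_2$. By Lemma 2.1, $I\cup Y$ lies in the interior of a cube of side $\Delta=C\ell q$, which we fix.

\head{Lemma 3.5.} If $\delta$ and then $\eta$ are small enough, there is $c_\delta>0$ for which the following holds for large $J$. There are sets $A$ and $\Omega$ as in Section 3.1, with $I\setminus Y\subset A\subset I\cup Y$, such that $A$ avoids the defective blocks of $D$ and the trace $\alpha$ of $F$ on $A$ satisfies
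\[
\cost(\alpha)\le\min\big(C\ell^2q,\ b_I-c_\delta\ell^2q+C\ell^2q'\big).
\]
Here $b_I$ counts the boundary edges in $Y$ that are not contained in $A$. Given $I$ and $D_2$, there are $e^{o(\ell^3q)}$ possibilities for $(A,\Omega)$. The cells that meet both $A$ and its complement have $o(\ell^3q)$ vertices.

\sub{Proof.} Let $b(Y)$ be the number of boundary edges in $Y$, and let $C_1$ be a large constant.

\sub{CASE 1: $b(Y)\ge C_1\ell^2q$.} Put $A=I\setminus Y$, and let $\Omega$ consist of the other vertices within distance two of $A$. Add no edges inside $\Omega$. By Lemma 2.1, some connected $T\supset\Omega$ has size $O(\ell^2q)$. The cost is $O(\ell^2q)$ and $b_I=b(Y)$, which suffices. End of Case 1.

\sub{CASE 2: $b(Y)<C_1\ell^2q$.} Now the second bound on the cost implies the first. We choose $A$ and $\Omega$ at random and prove the second bound on average. Call a quantity \textit{negligible} if its mean absolute value is at most $(C\delta+C_\delta\eta^{1/3}+o(1))\ell^2q$.

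\sub{Step 1: two cutoff functions.} Consider a mixed block with no defective block nearby. It and its neighbours include either a block that is neither full nor thin, or a full and a thin block that share a face. Hence $I\cap D_2$ contains at least $cq-Cq'$ disjoint boxes $R$ with the following properties. Each consists of two blocks, has at least $\delta\ell^3$ occupied and $\delta\ell^3$ vacant vertices, and touches no defective block. On each such $R$ we use a function $\chi$ from Lemma 3.4, rescaled by $\ell$. It is chosen in Step 5, using $F$ only.

Put $\tau=(1-\gamma)/8$. Take a smooth function that equals $1$ within distance $\ell/10$ of $I$ and vanishes beyond distance $\ell/5$. Multiply it by a similar cutoff that vanishes within $\ell/10$ of the defective blocks of $I\cap D_2$, and by $1-\tau\chi$ on each $R$. Call the result $\theta$.

Let $\psi$ be smooth, equal to $0$ outside $I$ and within $\ell/10$ of $D$, and equal to $1$ at the points of $I$ further than $\ell/5$ from $D$. Both functions take values in $[0,1]$ and vary on the scale $\ell$. We will discard $F$ where $\theta$ is small and leave it untouched where $\psi$ is large.

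Choose independent uniform $t,t'\in(0,1)$, and put $\theta'=\rho*1_{\{\theta>t\}}$ and $\psi'=\rho*1_{\{\psi>t'\}}$. By the coarea formula,
\begin{equation}\label{coarea}
\E\theta'=\theta+o(1),\qquad \E|\nabla\theta'|_\infty\le\rho*|\nabla\theta|_\infty=|\nabla\theta|_\infty+o(1/\ell),
\end{equation}
and likewise for $\psi'$.

\sub{Step 2: the regions.} Call a grid cube of side $M$ \textit{pure} if, within distance $10M$ of it, either at most $\eta M^3$ vertices are occupied or at most $\eta M^3$ are vacant. Set $u_0=0$ on the cube in the first case and $u_0=1$ in the second.

A grid cube is \textit{active} if it is within distance $5M$ of $\{\theta=t\}$, of $\{\psi=t'\}$, or of an impure cube that meets $\{\theta>t,\psi<t'\}$. An inactive cube is \textit{kept} if $\theta>t$ on it and either $\psi>t'$ or $u_0=1$. The other inactive cubes are \textit{exterior}. Kept and exterior cubes are at least $5M$ apart.

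Shift all grid cubes by a uniform vector in $\{0,\dots,M-1\}^3$. Let $A$ be the union of the shifted kept cubes, and $\Omega$ the union of the shifted active ones. These sets have all the asserted properties apart from the bound on the cost.

By (F2), at most $C\eta^{-2/3}b(Y)/M^2$ impure cubes are involved. A cube is near one of the level sets with probability at most $C_\delta M/\ell$. Therefore $\eta M^2$ times the number of active cubes is negligible. In particular, so is an error of $O(M^2/k)$ per active cube, or of $O(r^{-2}+1/J)$ per vertex of $\Omega$.

\sub{Step 3: the gluing.} Let $u,\sigma,\nu,g,\varphi$ belong to $F$, and let $s$ be the field $\sigma$ of $\pi$. Put
\[
f=\theta'\sigma+\big[1-\theta'\big(u+\psi'(1-u)\big)\big]s .
\]
By Lemma 3.2(a), $f$ satisfies the hypotheses of Lemma 3.3. We apply that lemma in each cube of $\Omega$. Across faces shared with $A$ we prescribe the edges of $F$, and across faces shared with exterior cubes those of $\pi$. Across the other faces we choose edges that reproduce the tile fluxes of $f$ up to $O(M^2/k)$ in total, avoiding the rim of the face.

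We claim that the sum of the errors $\mathcal E$ is negligible, and that so is the number of vacant vertices outside $\Omega$ and adjacent to it. On a face shared with $A$ we have $|f-\sigma|\le C(1-u)$. On a face shared with an exterior cube, either $f=s$, or $u_0=0$ and $|f-s|\le C(u+1/r)$.

Average over the shift. Next to a cube that was classified by its value of $u_0$, these differences integrate to $O(\eta M^2)$ over the face, and $A$ has $O(\eta M^2)$ vacancies at the face. Any other kept cube next to $\Omega$ lies within $CM$ of $\{\psi=t'\}$, in full blocks. A given vertex is that close with probability $O(M/\ell)$, so these faces contribute $O(\delta\ell^2q)$ in total.

Only a fraction $O(r/M)$ of the boundary edges in $Y$ lie within $2r$ of a face, on average. So Lemma 3.2(c) lets us pass from $\sigma$ to $F$. Lemma 1.6(a) and (c) give the corresponding bounds for $\pi$. This proves the claim.

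Join each set $T$ by a path of length $O(\ell)$ to a tree of size $O(\ell q)$ that runs through $I\cap D_2$. We obtain a gluing whose cost is at most $3\int_\Omega|\dv f|$ plus a negligible term.

\sub{Step 4: the divergence.} Since $\psi'=0$ wherever $\nabla\theta'\ne0$, we have
\[
|\dv f|\le\theta'\big|\nu-(1-\psi')s\cdot\nabla u\big|+|(\sigma-us)\cdot\nabla\theta'|+C(1-u)|\nabla\psi'|+|\dv s| .
\]
The last two terms have negligible integrals over $\Omega$, by \eqref{coarea} and Lemmas 3.2(b) and 1.6(c).

Up to $O(1/r)$, the field $s$ equals its value at a nearest vertex. The law of that value is invariant under the symmetries of the cube. Also $|s|_1\le1+O(1/r)$ and $\E(|s|_1-\gamma)_+=o(1)$. In particular $3\E|s_i|\le1-4\tau$ for large $J$.

For a symmetric random variable $\xi$ we have $\E|a-\xi|=\E\max(|a|,|\xi|)$. So, up to $O(r^{-2})$,
\[
3\,\E_\pi\big|\nu-(1-\psi')s\cdot\nabla u\big|
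\le3|\nu|+3\sum_i\E|s_i|\,(|\partial_iu|-|\nu|)_+\le B-4\tau g .
\]
In the same way $\E_\pi|(\sigma-us)\cdot\nabla\theta'|\le G|\nabla\theta'|_\infty$, where $G=\E_\pi\max(|\sigma|_1,u|s|_1)+O(1/r)$. Since $\min(u,\gamma)\le\gamma u+u(1-u)$, Lemma 3.2(a) gives
\begin{equation}\label{G}
G\le u+o(1),\qquad G\le\gamma u+u(1-u)+\varphi+o(1).
\end{equation}

From now on form $B$ from the boundary edges in $Y$ only. This does not change it on $\Omega$ or on the boxes $R$. We have $\theta'=1$ on $A$, and $b_I=\int B-\int_AB$ up to a negligible term. Using \eqref{coarea}, we find that up to negligible terms
\begin{equation}\label{gain}
\E[b_I-\cost(\alpha)]\ge\int(1-\theta)B+4\tau\,\E\int_\Omega\theta'g-3\int G|\nabla\theta|_\infty .
\end{equation}

\sub{Step 5: the gain.} Outside the boxes $R$, the function $\theta$ varies only in thin blocks and near defective ones. There the last integral in \eqref{gain} is at most $C\ell^2q'$ plus a negligible term.

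Let $\zeta$ be a function with values in $[0,1]$ and Lipschitz constant $O(1/M)$ that equals $1$ on the impure cubes and vanishes at distance $M$ from them. In a box $R$ we have $\theta\ge\frac12$, and $\Omega$ contains every point with $\theta'\zeta>0$. So the contribution of $R$ to \eqref{gain} is at least
\[
\tau\int_R\big(\chi\zeta(B+2g)-3G|\nabla\chi|_\infty\big).
\]
By Lemma 3.2(b), we may replace $B+2g$ here by $3|\nabla u|_\infty$.

Put $v=\zeta u+(1-\zeta)u_0$. Adjacent pure cubes have the same $u_0$, so $v$ is Lipschitz and
\[
|\nabla v|_\infty\le\zeta|\nabla u|_\infty+|\nabla\zeta|_\infty|u-u_0| .
\]
The last term integrates to $O(\eta M^2)$ per impure cube, which is negligible. The integrals of $|v-u|$ and of $\varphi$ over $R$ are $O(\eta\ell^3)$. The Poincar\'e inequality gives $\sum_R\int_Ru(1-u)\le Cr\,b(Y)=o(\ell^3q)$.

Now choose $\chi$ by applying Lemma 3.4 to $v$. By \eqref{G}, the boxes contribute at least $c\delta^{2/3}\ell^2$ each, up to errors whose sum is negligible. Therefore
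\[
\E[b_I-\cost(\alpha)]\ge\big(c\delta^{2/3}-C\delta-C_\delta\eta^{1/3}-o(1)\big)\ell^2q-C\ell^2q' .
\]
Choose $\delta$ and then $\eta$ so that the bracket is positive. Some outcome is at least as good as the average. End of Case 2. $\square$

\subsection{Proof of Proposition 2.2}

Apply Lemma 3.5 to every island. Fix the set $X'$ of defective blocks of $D$. For each island fix also its sets $A$ and $\Omega$, and its cost rounded up to an integer. There are $e^{o(J\ell^2|D_2|)}$ choices.

Let $A^*$ be the union of the sets $A$, and let $y$ be the sum of the rounded costs. By Lemma 3.1 and $p=o(1)$, the possible traces on $A^*$ have total weight at most
\begin{equation}\label{kept}
\exp\big(p\ell^3|D^c|+Jy+o(J\ell^2|D_2|)\big).
\end{equation}

Let $b'$ count the boundary edges not contained in $A^*$. Different islands have disjoint sets $Y$. So a convex combination of the two bounds in Lemma 3.5 gives
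\begin{equation}\label{saving}
b'-y\ge c'_\delta(b'+\ell^2|D_2|)-C_2\ell^2|X'|,
\end{equation}
with $c'_\delta>0$ and $C_2$ absolute.

A block of $D_1$ that does not touch $D_2$ is thin, nonempty, and disjoint from $A^*$. Hence $|D_1|\le b'+26|D_2|$. By (F2), at most $C\ell(b'+\ell^2|D_2|)$ occupied vertices lie outside $A^*$.

Given the trace on $A^*$ and the number $b'$, we now sum the factors $e^{\lambda N}$ over the rest of $F$. The $b'$ boundary edges lie within distance $\ell$ of $\Sigma$. So there are at most $e^{|\Sigma|}(C\ell^3)^{b'}$ choices for them, and they determine the occupied set. For the edges of $F$ we have the following factors.
\begin{enumerate}
\item A marked block contributes at most $e^{C\ell^3}$. The remaining items concern unmarked blocks.
\item A fully occupied cell contributes at most $H_ke^{\lambda k^3}=e^{o(k^3)}$.
\item A partly occupied cell contains a boundary edge and contributes at most $e^{Ck^3}=e^{o(J)}$.
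\item The cells cut by the boundary of $A^*$ contribute $e^{o(\ell^3|D_2|)}$ together.
\item By Lemma 1.5, a block of $X'\setminus X$ contributes a further factor $e^{-(h\eta/4-o(1))\ell^3}$.
\end{enumerate}
The sum is therefore at most
\[
\exp\Big(o(J)(b'+\ell^2|D_2|)+C\ell^3|X|-\tfrac14h\eta\,\ell^3|X'\setminus X|\Big).
\]

Multiply this by \eqref{kept} and by $e^{-Jb'}$, and use \eqref{saving}. Choose $K\ge4C_2/(h\eta)$, so that the last term above pays for the blocks of $X'\setminus X$. Summing over $b'\ge|D_1|-26|D_2|$ and over the fixed choices gives the proposition. $\square$

\subsection{Summary}

Where the boundary of $F$ has both colours, their fluxes cancel, and this is the term $g$. Where it has one colour, a cut slightly further inside is cheaper, unless the inside is frozen. Frozen regions lose entropy. Only Lemma 3.3 remains to be proved.

\section{Refilling a cube}

We fill the cube with pieces of two kinds. Seams reconcile different patterns of edges and supply the ports. Bricks carry flux and turn it around corners.

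\subsection{Seams}

We use a routing theorem of Alon, Chung and Graham \cite{ACG}: any permutation of the vertices of an $a\times b$ grid is a product of at most $2a+b$ rounds of disjoint exchanges of neighbours.

\head{Lemma 4.1.} Let $a\le M$ be even. Consider a box with an $a\times a$ cross-section and length at least $ka$. Prescribe the edges that cross its two end faces, with fluxes $\phi_1$ and $\phi_2$ in the direction of its axis. Then these edges extend to a configuration in the box with at most $|\phi_1-\phi_2|/2$ vacancies and at most one end in the box. It has a disjoint family of ports for which the occupied vertices of the box form at most $a$ linked classes.

\sub{Proof.} Let the axis be the $x$-axis. Between two consecutive planes, call each absent $x$-edge a \textit{particle}. Give it sign $+$ if its left endpoint is white, and $-$ otherwise. The flux is the sum of the signs.

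We build the configuration from the left, one plane at a time. In a plane we choose disjoint pairs of adjacent $x$-lines, each carrying a particle, and add the edge that joins each pair. The degree condition then determines what follows.
\begin{enumerate}
\item In a pair with one particle, the particle moves to the other line and keeps its sign.
\item In a pair with two particles, which have opposite signs, both disappear.
\item An unpaired line without a particle continues straight.
\item An unpaired particle leaves a vacancy, stays on its line, and changes sign.
\end{enumerate}
In every case each occupied vertex of the plane is joined to the next plane. We build from the right by the mirror rules.

Suppose that $\phi_1\ge\phi_2$. Use the fourth rule $\lfloor(\phi_1-\phi_2)/2\rfloor$ times, on positive particles from the left or negative particles from the right. The two fluxes now differ by at most one. We create no more vacancies.

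Group the lines into \textit{lanes} $\{2i-1,2i\}\times\{z\}$, which form an $\frac a2\times a$ grid. By default we pair the two lines of every lane that has a particle. After one plane, each lane has at most one particle, which alternates between its lines.

Within two planes a particle is adjacent to a line of any given neighbouring lane. Pairing these lines moves the particle there if that lane has none, and removes both particles if it has one of opposite sign. So two planes suffice for a round of exchanges, except that opposite particles disappear when exchanged.

Give every particle of the minority sign a partner of the other sign. Route partners to neighbouring lanes and exchange them. Every couple loses a member, so at least half of the minority disappears. After $O(\log a)$ repetitions only one sign remains. Route those particles to an initial segment of a fixed ordering of the lanes. All this takes $O(a\log a)=o(ka)$ planes.

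The states reached from the two sides now differ in at most one edge. Omit that edge where they meet, which leaves at most one end. Just before the meeting place, insert a few planes that follow the default rule. Every occupied vertex is joined to this stretch or to the end.

In this stretch, a lane without a particle has two straight lines, which form a port. Either line forms a port with an $x$-edge beside it in the $z$-direction. Two lanes with particles that are adjacent in the $z$-direction have $y$-edges that form a port. Take the ports within lanes at one place, those between heights $z$ and $z+1$ with $z$ odd at a second, and those with $z$ even at a third. They are disjoint, and they link all lanes with the same $i$. $\square$

\subsection{Bricks}

\head{Lemma 4.2.} In a cube of even side, choose $j\le2$ faces as entrances and $j$ other faces as exits. Prescribe all edges directed into the cube across an entrance, all edges directed out across an exit, and no other edges leaving the cube. Then these edges extend to a forest that occupies the whole cube. It has no ends in the cube if $j>0$, and two if $j=0$.

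\sub{Proof.} If $j=0$, take a Hamiltonian path. Otherwise pair entrances with exits, pairing opposite faces whenever possible.

Suppose that a pair is entered in direction $e$ and left in direction $e'$. If $e=e'$, match each black $v$ to $v+e$. If not, we may take the cube to be $\{1,\dots,L\}^3$, with $e=e_1$ and $e'=e_2$. Match each black $v$ to $v+e_1$ if $v_1+v_2\le L$, and to $v+e_2$ otherwise. Either rule gives a perfect matching of $\Z^3$. Its edges leaving the cube are exactly those prescribed on the two faces.

\sub{CASE 1: $j=1$.} Add the perfect matching of the cube along an axis orthogonal to $e$ and $e'$. Traverse the first matching from black to white and the second from white to black. The inner product with $e+e'$ increases on the first and is unchanged on the second. So there is no cycle. End of Case 1.

\sub{CASE 2: $j=2$.} Let the second pair have directions $d,d'$. By our choice of pairs, $\{e,e'\}$ and $\{d,d'\}$ are disjoint. So the two matchings share no edge. Traversing them as before, the inner product with $e+e'-d-d'$ increases at every step. End of Case 2. $\square$

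\subsection{Proof of Lemma 3.3}

\sub{Step 1: a flow on a coarse grid.} Let $Q'$ be the concentric cube at distance $k^{38}$ from the boundary of $Q$. Cut it into at most $k^{15}$ \textit{chambers} of side $m=k^{35}$.

Map $Q$ onto $Q'$ one coordinate at a time. The map is the identity at distance at least $k^{39}$ from the ends of the interval, and has slope $1-1/k$ elsewhere. Call a tile \textit{central} if it is at distance at least $k^{39}$ from the edges of $Q$. The image of a central tile is its orthogonal projection on the boundary of $Q'$.

Assign to each face of a chamber the flux of $f$ through its preimage, multiplied by $2(1-C/k)/m^2$. On the preimage of a chamber, $f$ varies by $O(1/k)$. So if $C$ is large, each value is at most $1$ in absolute value, and the absolute values around a chamber sum to at most $4$.

In each chamber, reduce the inflows or the outflows, whichever have the larger sum, until the two sums are equal. They are then at most $2$. The two sides of a face may now disagree. The total reduction is at most $2m^{-2}\int_Q|\dv f|$.

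\sub{Step 2: rounding.} We encode these values as a circulation. Each face is a node. Each chamber is an arc, fed by arcs from its inflow faces and feeding arcs to its outflow faces. Each central tile is a node, joined to the faces in its image by arcs that carry the unreduced values. One more such node serves the other faces on the boundary of $Q'$. Finally a root is joined to all these nodes, by arcs that balance them.

A real circulation is an average of integer circulations in which each arc is rounded up or down; this is the integrality theorem for flows \cite{Sch}. Such a rounding preserves the mean absolute value on every arc. So we may choose one in which the arcs between faces and the root carry at most $2m^{-2}\int_Q|\dv f|$ in total absolute value.

Each chamber now has equally many entrances and exits, at most two. The total through each tile node has changed by less than one.

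\sub{Step 3: filling.} In each chamber take the concentric cube of side $m-k^{28}$, called its \textit{brick}, and fill it by Lemma 4.2. Divide the gap between two facing bricks into boxes with cross-section $k^{27}\times k^{27}$, and fill each by Lemma 4.1. Use Lemma 4.1 also on the box between each central tile and the plane of the nearest brick faces.

Add no other edges, and omit the edges that would leave a brick without entering one of these seams.

\sub{Step 4: estimates.} An entrance or exit has flux $\frac12m^2(1-O(k^{-7}))$. So the flux differences in all the seams sum to at most
\[
\int_Q|\dv f|+\mathcal E+O(M^2/k).
\]
The seams have at most half this many vacancies, and each has six edges.

The unfilled part of $Q$ lies along the edges of the chambers and along the edges of $Q$. Its surface area is $O(k^{15}k^{28}m+k^{39}M)=O(M^2/k)$. This proves (b).

Put into $T$ the non-central part of the outer layer of $Q$, and the non-central part of the layer that contains the outermost brick faces. These are two connected sets of size $O(M^2/k)$. Add the remaining ends and one vertex from each linked class of each seam.

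There are $O(k^{31})$ inner seams and $O(k^6)$ outer ones, so we have added $O(k^{58})$ vertices. By (F1), connecting them takes $O(Mk^{39})=O(M^2/k)$ more. Every path in a brick reaches a seam or an end. This proves (a). $\square$

\subsection{Summary}

A slowly varying current within the bounds of Lemma 3.2(a) can be realized with one vacancy for every two units of divergence, and with nearly all cycles linked by ports. Theorem I.1 is now proved.

\section{The diameter}

In this chapter $J$ is fixed, constants may depend on it, and $o(\cdot)$ refers to $n\to\infty$. Distances are measured in blocks. Each walk carries the marks $X$ of Section 2.3. These blocks are nonempty, so $S$ is connected, and so is $\Sigma$ by Lemma 2.1.

By \eqref{tail} and Lemma 2.5, there is $C_3$ such that the walks with $|\Sigma|>C_3n^{2/3}$ have weight at most $e^{-n^{2/3}}P_{n^*}$. For the other walks, each projection has at most $\ell^2|\Sigma|\le Cn^{2/3}$ points.

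Put $L=\log n$ and $t_1=n^{1/3}L$. Call a walk \textit{long} if $|\Sigma|\le C_3n^{2/3}$ and it violates the diameter bound of Theorem I.2. For a long walk $|S|\le Cn$, so every block of $S$ is within $Cn^{1/3}$ of $\Sigma$. We will cut off a part of $S$ whose surface is large for its volume.

\subsection{Choosing the cut}

For $P\subset\Sigma$ and an integer $t\ge t_1$, let $U$ be the set of blocks within distance $t$ of $P$, and let $V$ be the set at distance exactly $t+1$. Put $s=|\Sigma\setminus U|$ and $m=|S\setminus U|$.

\head{Lemma 5.1.} For a long walk we can choose $P$ and $t$ such that $P$ contains the blocks of both ends, $|P|\le CL^2$, $t\le CLt_1$, and
\[
s\ge ct_1L^{10},\qquad |\Sigma\cap V|\le\frac{2s}{t_1},\qquad |S\cap V|=o(s/L),\qquad m^{2/3}=o(s).
\]

\sub{Proof.} Among the choices in which $P$ contains the blocks of both ends, minimize
\[
\log(1+s)+\log(1+m)+\frac{|P|}L+\frac t{t_1}.
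\]
The minimum is $O(L)$, which bounds $|P|$ and $t$. On some axis, $\Sigma$ projects onto an interval of length at least $ct_1L^{10}$, while $U$ projects onto $O(t_1L^3)$ points. This bounds $s$.

Comparison with $t+1$ gives $|\Sigma\cap V|\le2s/t_1$ and $|S\cap V|\le2m/t_1\le Cm^{2/3}/L$.

A cube of side $t_1/2$ that meets $S$ can be covered by adding one point to $P$. So it contains at most $2m/L$ blocks of $S\setminus U$. Tile space by such cubes and apply (F2) in each. The boundary blocks of $S\setminus U$ lie in $\Sigma\setminus U$ or in $S\cap V$, so
\[
s+|S\cap V|\ge cL^{1/3}m^{2/3}.
\]
The last two claims follow. $\square$

\subsection{Proof of Theorem I.2}

Fix $P,t,s,m$ and the sets $X$ and $S\cap V$. For a given $s$ there are $e^{o(s)}$ choices. Let $F_{\rm in}$ and $F_{\rm out}$ consist of the edges of the walk inside $U$ and outside $U$. They determine the walk up to $e^{o(s)}$ choices, and its weight is at most $e^{o(s)}w(F_{\rm in})w(F_{\rm out})$.

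For $F_{\rm out}$, mark $X\cup(S\cap V)$. The blocks of the original $D$ and of $U\cup V$ are not dense, and every component of $U\cup V$ meets the original $D$. So the marks are admissible. The new surface contains $\Sigma\setminus(U\cup V)$, which has at least $s/2$ blocks. By Corollary 2.3, the possible $F_{\rm out}$ have total weight at most $e^{-s+o(s)}$.

For $F_{\rm in}$, translate the components of $U\cup V$ so that they lie, without touching, in a cube of side $Ct_1L^3$. The set $V$ has $O(|P|^3)$ components. A component of $S\cap V$ either is one of them or contains a block of $\Sigma$. By (F1), the ends of the translated forest lie in a connected set of size at most
\[
C|S\cap V|+Ct_1L^3\big(s/t_1+L^6\big)^{2/3}=o(s).
\]
Repair along this set.

Every block of $\Sigma$ is nonempty or touches a nonempty block, so at least $cs$ vertices of the walk lie outside $U$. Hence the resulting polygon has $n'$ vertices, with $n-Cm\le n'\le n-4$. By Lemmas 2.5 and 5.1,
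\[
P_{n'}\le2P_{n^*}/P_{n^*-n'}\le e^{o(s)}P_{n^*}.
\]
So the possible $F_{\rm in}$ have total weight at most $e^{o(s)}P_{n^*}$.

Summing over $s\ge ct_1L^{10}$, the long walks have weight at most $e^{-t_1}P_{n^*}$. Since $W_n\ge cP_{n^*}$, the theorem follows for walks. Deleting an edge maps polygons injectively to walks with the same weight and, up to translation, the same vertex set. So it follows for polygons as well. $\square$

\subsection{Summary}

A long walk has a thin part that can be removed and replaced by a compact polygon, with a large gain in weight.

\section{Conclusion}

\subsection{Summary of results}

At strong attraction, self-avoiding walks and polygons in $\Z^3$ have a common free energy, a surface correction of exact order $n^{2/3}$, and size exponent $1/3$. The proof does not need the value of the Hamiltonian entropy $h$. It also does not need uniqueness of the dense state, or that this state has zero mean current.

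\subsection{Extensions and future work}

The logarithms in Theorem I.2 come from Lemma 5.1. We expect them to be unnecessary, and we expect a limit shape.

\head{Conjecture 6.1.} For large $\beta$, the walk, centred and rescaled by $n^{-1/3}$, converges in probability to a deterministic convex body in the Hausdorff metric.

\end{document}
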